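\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\bt}{\bar\theta}
\newcommand{\erfc}{\operatorname{erfc}}

\begin{document}

\title{\bf Resolution into Phase Boundaries for the Nonisothermal Compressible Fluid Models of Korteweg Type with Large Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the one-dimensional Cauchy problem for a viscous, heat-conducting Korteweg fluid whose pressure is of van der Waals type, so that liquid and vapor can coexist. The class considered contains the Carnahan--Starling--van der Waals fluid with constant viscosity, capillarity and heat conductivity. We prove that strong solutions exist globally for data of any size, and we describe their large-time behavior. A stable constant state attracts every solution. At saturation, every solution splits into finitely many equilibrium liquid--vapor interfaces which separate from one another. For a metastable far field, either the mass of the new phase is unbounded or the solution splits into finitely many critical nuclei. A single interface is asymptotically stable, up to a shift, against all perturbations that add less than twice its energy. To leading order the shift is given by a Stefan law in terms of the initial entropy. It is always $o(t^{1/4})$, and this exponent is sharp.
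\end{abstract}

\section{Introduction}

In one space dimension, the model of Korteweg, Dunn and Serrin \cite{DS} for a heat-conducting capillary fluid is
\begin{equation}\label{euler}
\left\{\begin{aligned}
&\rho_t+(\rho u)_y=0,\\
&(\rho u)_t+(\rho u^2+p)_y=(\mu u_y+\mathsf K)_y,\\
&(\rho\mathsf E)_t+((\rho\mathsf E+p)u)_y=\big(k\theta_y+(\mu u_y+\mathsf K)u-\kappa\rho\rho_yu_y\big)_y .
\end{aligned}\right.
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the temperature $\theta$. The coefficients $\mu(\rho)$, $\kappa(\rho)$, $k(\theta)$ are the viscosity, the capillarity and the heat conductivity, and $\mathsf K=\kappa\rho\rho_{yy}+\frac12(\rho\kappa'-\kappa)\rho_y^2$. The model was designed for liquid--vapor transitions, and accordingly we take
\begin{equation}\label{eos}
p=\theta P(\rho)-a\rho^2,\qquad \mathsf E=\tfrac12u^2+c_v\theta-a\rho+\frac{\kappa}{2\rho}\rho_y^2,\qquad 0<\rho<1/b,
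\end{equation}
with positive constants $a,b,c_v$. Below the critical temperature, $p$ is not monotone in $\rho$.

For small data, the nonisothermal system has been studied near constant states \cite{HL,Haspot} and near Riemann patterns \cite{HK}. For large data, most of the literature is barotropic: see \cite{BDL,GL,BH,ABS} for weak solutions and for one-dimensional problems, and \cite{GHMZ,HM} for recent results on strong solutions in several dimensions. Chen, He and Zhao \cite{CHZ} constructed global large solutions of \eqref{euler} for the ideal gas with power-law coefficients. They obtained time-uniform bounds and convergence to a constant state when the adiabatic exponent is close to $1$. Their work is the starting point of this paper. An ideal gas, however, has only one phase.

Much less is known when the pressure is not monotone. In the isothermal case, diffuse phase boundaries go back to Slemrod \cite{Slemrod}, and Zumbrun \cite{Zumbrun} studied their stability under small perturbations. Tsyganov \cite{Tsyganov} treated large isothermal solutions on a bounded interval. See also \cite{GKT} for energetically stable equilibria, and \cite{CPSW} for van der Waals fluids without capillarity. With heat conduction, the closest large-data results concern shape memory alloys on a bounded interval \cite{SZZ}, where the free energy is a polynomial and the volume is unconstrained. We know of no earlier description of the large-time behavior of large solutions of \eqref{euler}--\eqref{eos} on the line, and no proof of nonlinear stability of its liquid--vapor interface. This paper provides both.

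We now state the results. Put $v=1/\rho$ and let $h$ be a primitive of $v\mapsto P(1/v)$, so that the entropy is $s=c_v\ln\theta+h(v)$. We assume:
\begin{itemize}
\item[(A1)] $P\in C^\infty[0,1/b)$, $P(0)=0$, $P'>0$, $P'''>0$, and $h(v)\to-\infty$ as $v\to b$.
\item[(A2)] For some $\beta\in\R$, the functions $\mu(\rho)$ and $\rho^{-\beta}\kappa(\rho)$ are smooth and positive on $[0,1/b)$. The function $k$ is smooth and positive on $(0,\infty)$, and $\inf_{\theta\ge1}k>0$.
\item[(A3)] $\int_b^{2b}\sqrt{\kappa(1/v)|h(v)|}\,dv=\infty$.
\end{itemize}
The Carnahan--Starling law \cite{CS},
\[
P=R\rho\,\frac{1+\eta+\eta^2-\eta^3}{(1-\eta)^3}=R\rho\Big(1+\sum_{n\ge1}(n^2+3n)\eta^n\Big),\qquad \eta=b\rho,
\]
has $|h|\sim Rb^2(v-b)^{-2}$. It therefore satisfies (A1)--(A3) with constant $\mu,\kappa,k$, and also with $\kappa=\rho^\beta$, $k=\theta^\lambda$ for all $\beta\in\R$, $\lambda\ge0$. The classical law $P=R\rho/(1-b\rho)$ satisfies (A3) if $\kappa\ge c(1-b\rho)^{-2}$ near $\rho=1/b$. For this law with constant $\kappa$, see Remark \ref{rem}.

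In Lagrangian coordinates, with $\nu(v)=\mu(1/v)/v$ and $K(v)=\kappa(1/v)v^{-5}$, the system becomes
\begin{equation}\label{sys}
\left\{\begin{aligned}
&v_t=u_x,\\
&u_t+p_x=(\nu u_x-\Sigma)_x,\qquad \Sigma=Kv_{xx}+\tfrac12K'v_x^2,\\
&c_v\theta_t+\theta h'(v)u_x=\Big(\frac{k\theta_x}{v}\Big)_x+\nu u_x^2,
\end{aligned}\right.
\end{equation}
where $p=\theta h'(v)-av^{-2}$. We prescribe initial data with
\begin{equation}\label{data}
v_0-v_\pm\in L^2(\R_\pm),\qquad (v_{0x},u_0,\theta_0-\bt)\in H^1(\R),\qquad \inf v_0>b,\qquad \inf\theta_0>0 .
\end{equation}
The far-field states $v_\pm>b$, $\bt>0$ are assumed to be in equilibrium with each other and mechanically stable. That is, $p(v_\pm,\bt)=\bar p>0$, and
\[
W(v):=\int_{v_-}^v\big(\bar p-p(r,\bt)\big)\,dr\quad\text{satisfies}\quad W(v_+)=0,\quad W''(v_\pm)>0 .
\]
With $\Phi(r)=r-1-\ln r$, the energy and its dissipation are
\[
E=\int\Big(\frac{u^2}2+\frac{Kv_x^2}2+W(v)+c_v\bt\,\Phi\Big(\frac\theta\bt\Big)\Big)dx,\qquad
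D=\bt\int\Big(\frac{\nu u_x^2}{\theta}+\frac{k\theta_x^2}{v\theta^2}\Big)dx .
\]
We write $E_0=E(0)$.

By (A1), $W\to\infty$ at both ends of $(b,\infty)$, and $W'$ has at most three zeros, counted with multiplicity. Hence exactly one of the following cases occurs.
\begin{itemize}
\item[(S)] \emph{Stable far field:} $v_-=v_+$, and $W>0$ elsewhere.
\item[(C)] \emph{Coexistence:} $W\ge0$ has two nondegenerate zeros $v_l<v_g$, with a local maximum $v_\#$ between them, and $v_\pm\in\{v_l,v_g\}$.
\item[(M)] \emph{Metastable far field:} $v_-=v_+$ and $\min W<0$. Going from $v_-$ toward the global minimum of $W$, one meets first a local maximum $v_\#$ and then a simple zero $v_*$.
\end{itemize}
The \emph{wells} are $v_l,v_g$ in case (C), and $v_-$ in the other two cases. In case (M), let $m(t)$ be the measure of the set where $v(t,\cdot)$ lies beyond $v_\#$, as seen from $v_-$. This is the mass of the new phase. In cases (S) and (C) put $m\equiv0$.

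\begin{Theorem}\label{T1}
Assume (A1)--(A3). For all data \eqref{data}, system \eqref{sys} has a unique global strong solution. If $m$ is bounded, and in particular in cases (S) and (C), there is a constant $C$ such that for all $t\ge0$
\begin{equation}\label{bounds}
b+C^{-1}\le v\le C,\qquad C^{-1}\le\theta\le C,\qquad \|(v_x,u,\theta-\bt)(t)\|_1^2+\int_0^t\|(u_x,\theta_x)\|^2dt'\le C .
\end{equation}
\end{Theorem}

A \emph{profile} is a nonconstant solution of
\begin{equation}\label{prof}
K(Q)Q''+\tfrac12K'(Q)Q'^2=W'(Q)
\end{equation}
which tends to wells as $x\to\pm\infty$. Then $(Q,0,\bt)$ is a stationary solution of \eqref{sys}. In case (S) there are no profiles. In case (C) the profiles are the translates of an increasing and a decreasing \emph{interface} between $v_l$ and $v_g$. In case (M) they are the translates of the \emph{critical nucleus}, which leaves $v_-$, turns at $v_*$ and returns. Their energy is
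\[
E_*=\int_{v_l}^{v_g}\sqrt{2KW}\,dv\quad\text{in case (C)},\qquad E_*=2\Big|\int_{v_-}^{v_*}\sqrt{2KW}\,dv\Big|\quad\text{in case (M)}.
\]
We normalize profiles so that $0$ is the leftmost point where $Q=v_\#$.

\begin{Theorem}\label{T2}
In Theorem \ref{T1}, suppose that $m$ is bounded. Then there are an integer $N\ge0$, profiles $Q_1,\dots,Q_N$ and continuous functions $X_j(t)=o(\sqrt t)$, with $X_{j+1}-X_j\to\infty$, such that
\begin{equation}\label{res}
\lim_{t\to\infty}\sup_{x\in\R}\Big(\Big|v-v_--\sum_{j=1}^N\big[Q_j(x-X_j(t))-Q_j(-\infty)\big]\Big|+|u|+|\theta-\bt|\Big)=0 .
\end{equation}
In case (S), $N=0$. In the other cases $NE_*\le E_0$, and the following hold.
\begin{itemize}
\item[(i)] In case (C) the interfaces alternate. If $v_-\ne v_+$ and $E_0<3E_*$, then $N=1$. If $v_-=v_+$ and $E_0<2E_*$, then $N=0$.
\item[(ii)] In case (M), consider any solution with $E_0<E_*$, without assuming that $m$ is bounded. If $v_0$ does not take the value $v_*$, the solution converges uniformly to $(v_-,0,\bt)$. If $v_0$ takes the value $v_*$, then $m$ is unbounded.
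\end{itemize}
\end{Theorem}

The last theorem locates a single interface. Let $s_0$ be the initial entropy and $s_\pm=s(v_\pm,\bt)$. The specific heats at constant pressure and the thermal diffusivities of the two phases are
\[
c_p^\pm=c_v+\frac{\bt\,h'(v_\pm)^2}{W''(v_\pm)},\qquad d_\pm=\frac{k(\bt)}{v_\pm c_p^\pm}.
\]
For $v_-\neq v_+$, define
\begin{equation}\label{stefan}
\mathcal X(t)=-\frac1{s_+-s_-}\sum_\pm\int_{\R_\pm}\erfc\Big(\frac{|x|}{\sqrt{4d_\pm t}}\Big)(s_0-s_\pm)\,dx,\qquad \mathcal X^*(t)=\sup_{0<t'\le t}|\mathcal X(t')| .
\end{equation}
This is the displacement predicted by the linearized two-phase Stefan problem with latent heat $\bt(s_+-s_-)$.

\begin{Theorem}\label{T3}
In Theorem \ref{T2}, let $v_-\ne v_+$ and $N=1$. Then $X=X_1$ satisfies
\begin{equation}\label{law}
|X(t)-\mathcal X(t)|\le C\Big(\ln t+\sqrt{\mathcal X^*(t)\ln t}\Big),\qquad t\ge2 .
\end{equation}
In particular $X(t)=o(t^{1/4})$, and $X(t)=O(\ln t)$ if $s_0-s_\pm\in L^1(\R_\pm)$.
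\end{Theorem}

\begin{Remark}\label{rem}
We comment on the scope of these results.
\begin{itemize}
\item Nothing is assumed to be small in Theorem \ref{T1} or in \eqref{res}: not the data, not the jump $v_g-v_l$, and not $1/c_v$.
\item The shift cannot be omitted, and the exponent $1/4$ is sharp. Take $v_0=Q_1$, $u_0=0$ and $\theta_0=\bt+\varepsilon(1+x^2)^{-q/2}$, with $\frac12<q<1$ and $\varepsilon>0$ small. Then $N=1$, and \eqref{law} gives $|X(t)|\sim ct^{(1-q)/2}$ with $c>0$.
\item In cases (S) and (C), all three theorems hold without (A3) provided that
\begin{equation}\label{noA3}
E_0<\Big|\int_{v_-}^{v_+}\sqrt{2KW}\,dv\Big|+2\int_b^{\min v_\pm}\sqrt{2KW}\,dv ;
\end{equation}
see Remark \ref{rem2}. Thus the interface is also asymptotically stable, up to a shift, for the classical van der Waals law with constant coefficients.
\item We do not treat that law with constant $\kappa$ at arbitrary energy. We also do not decide whether $N\ge2$ actually occurs, or whether $X(t)$ converges for integrable data.
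\end{itemize}
\end{Remark}

Let us describe the proofs. As in \cite{CHZ}, the method of Kanel' \cite{Kanel} bounds $v$ from below, and also from above if $\beta\le-2$. For $\beta>-2$, which includes constant capillarity, we use the fact that viscosity dominates capillarity near vacuum. The potential of a suitable effective velocity is a subsolution there, and a maximum principle takes the place of the representation formula of Kazhikhov--Shelukhin \cite{KS} and its localization by Jiang \cite{Jiang}. Effective velocities for capillary fluids appear in \cite{BDL,BH}.

The time-uniform temperature bounds of Li and Liang \cite{LL} for the Navier--Stokes system rest on dissipation integrals over all times. Here the corresponding integral for $v_x$ diverges as soon as an interface is present. We therefore work on unit time intervals and restart each estimate at a favorable time.

Theorem \ref{T2} then follows from compactness and the classification of stationary states. Resolutions of this kind are known for gradient systems \cite{Risler} and for the damped Klein--Gordon equation \cite{CMY}, and part (ii) uses the potential-well argument of Payne and Sattinger \cite{PS}. For Theorem \ref{T3} we test the entropy balance against a solution of the adjoint Stefan problem. Duality was used in a related way for the Cahn--Hilliard equation in \cite{OSW}. The boundary term is controlled by a dynamic Clausius--Clapeyron relation, and sound waves are removed by integration in time. No spectral information about the interface is needed.

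Sections 2, 3 and 4 contain the proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}.

\medskip
\noindent{\bf Notations:} $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_\infty$ are the norms of $L^2(\R)$, $H^1(\R)$ and $L^\infty(\R)$, and $\int$ without limits is taken over $x\in\R$. The letters $c,C$ denote positive constants. We write $\zeta=\theta-\bt$ and
\begin{equation}\label{sigma}
\sigma=\nu u_x-\Sigma-(p-\bar p)=\nu u_x-\Sigma+W'(v)-\zeta h'(v),
\end{equation}
so that $u_t=\sigma_x$.

\section{Proof of Theorem \ref{T1}}

Let $\mathbb X_T=H^1(0,T;L^2)\cap L^2(0,T;H^2)\subset C([0,T];H^1)$. A \emph{strong solution} on $[0,T]$ is a solution with $(v_x,u,\zeta)\in\mathbb X_T$, $\inf v>b$ and $\inf\theta>0$. For such a solution $v-v_0\in C([0,T];H^2)$.

\begin{Proposition}[Local existence]\label{P1}
There is a unique strong solution on an interval $[0,t_1]$, where $t_1$ depends only on $\|(v_{0x},u_0,\zeta_0)\|_1$ and on a compact subset of $(b,\infty)\times(0,\infty)$ containing the range of $(v_0,\theta_0)$.
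\end{Proposition}

\begin{proof}
Put $\mathbf U=(w,u,\zeta)$, where $w$ stands for $v_x$, and $v=v_0+\int_0^tu_x\,dt'$. The system reads
\[
\mathbf U_t=\mathbf A(v,\theta)\mathbf U_{xx}+\mathbf F,\qquad
\mathbf A=\begin{pmatrix}0&1&0\\-K&\nu&0\\0&0&k/(c_vv)\end{pmatrix}.
\]
Here $\mathbf F$ is a polynomial in $(w,\mathbf U_x)$ with coefficients smooth in $(v,\theta)$, and $|\mathbf F|\le C(|w|+|w|^3+|\mathbf U_x|+|\mathbf U_x|^2)$. The eigenvalues of $\mathbf A$ have positive real parts, and $\mathbf A(v_0,\theta_0)$ is uniformly H\"older continuous. Hence $\partial_t-\mathbf A(v_0,\theta_0)\partial_x^2$ has maximal $L^2$-regularity, by Plancherel's theorem and a partition of unity.

On a ball of $\mathbb X_{t_1}$ with the given initial value,
\[
\|(v-v_0,\theta-\theta_0)\|_{L^\infty_{t,x}}+\|\mathbf U_x\|_{L^2_tL^\infty_x}\le Ct_1^{1/4}.
\]
So $(\mathbf A(v,\theta)-\mathbf A(v_0,\theta_0))\mathbf U_{xx}+\mathbf F$ has norm and Lipschitz constant $O(t_1^{1/4})$ in $L^2_{t,x}$. The contraction principle applies, and the fixed point satisfies $w=v_x$.
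\end{proof}

In case (M), fix $W_1\in C_c^\infty(b,\infty)$ with $W_1\ge0$, supported strictly beyond $v_\#$, such that $W+W_1>0$ except at $v_-$. In cases (S) and (C) let $W_1=0$. Set
\[
\widetilde W=W+W_1,\qquad \widetilde E=E+\int W_1(v).
\]
Then $\widetilde W\ge0$ vanishes only at the wells, where it is nondegenerate. Moreover $\widetilde W\sim\bt|h|$ as $v\to b$, and $\widetilde W\sim\bar pv$ as $v\to\infty$.

\begin{Proposition}[A priori estimates]\label{P2}
Suppose that a strong solution on $[0,T]$ satisfies
\begin{equation}\label{M}
\sup_{[0,T]}\widetilde E+\int_0^TD\,dt\le M .
\end{equation}
Then \eqref{bounds} holds on $[0,T]$, with a constant that depends on $M$ and on the data but not on $T$.
\end{Proposition}

We first show that \eqref{M} is available.

\begin{Lemma}[Basic energy estimates]\label{L1}
We have $E'+D=0$ and $\widetilde E'+\frac12D\le C\widetilde E$.
\end{Lemma}

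\begin{proof}
Since $\int\Sigma u_x=-\frac d{dt}\int\frac12Kv_x^2$, multiplying the momentum equation by $u$ gives
\begin{equation}\label{mech}
\frac d{dt}\int\Big(\frac{u^2}2+\frac{Kv_x^2}2+W(v)\Big)+\int\nu u_x^2=\int\zeta h'u_x .
\end{equation}
Adding the temperature equation multiplied by $\zeta/\theta$, we get $E'+D=0$. Next,
\[
\int W_1'(v)u_x\le\tfrac12D+C\int_{\{v\in\operatorname{supp}W_1\}}\theta\le\tfrac12D+C\widetilde E,
\]
because $\widetilde W\ge c$ on $\operatorname{supp}W_1$ and $\theta\le C(1+\Phi(\theta/\bt))$.
\end{proof}

In Lemmas \ref{L2}--\ref{L5} we assume \eqref{M}, and constants are as in Proposition \ref{P2}. By \eqref{M}, for each $\varepsilon>0$ the set where $|\zeta|>\varepsilon$, or where $v$ is farther than $\varepsilon$ from the wells, has measure at most $C_\varepsilon$. Also $\int_{\{\theta>2\bt\}}\theta\le C$, and $\int_Jv\le C(1+|J|)$ for every interval $J$. With $\Theta(t)=\|\theta(t)\|_\infty$ we have
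\begin{equation}\label{Theta}
\Theta\le C(1+D\|v\|_\infty),\qquad \Theta^3\le C(1+\|\theta_x\|^2),\qquad \|\zeta\|^2\le C\Theta .
\end{equation}
The first two bounds follow by integrating the derivatives of $(\sqrt\theta-\sqrt{2\bt})_+$ and $(\theta-2\bt)_+^{3/2}$ and using the Cauchy--Schwarz inequality. The third follows from $\zeta^2\le C\Theta\,\Phi(\theta/\bt)$.

\begin{Lemma}[Bounds for $v$ by Kanel's method]\label{L2}
We have $v\ge b+C^{-1}$. If $\beta\le-2$, then also $v\le C$.
\end{Lemma}

\begin{proof}
Let $\Psi(v)=\int_{v_-}^v(2K\widetilde W)^{1/2}dr$. Then $\int|\Psi(v)_x|\le\widetilde E\le M$, so $|\Psi(v)|\le M$. By (A3), $\Psi\to-\infty$ as $v\to b$. As $v\to\infty$ we have $\Psi'\sim cv^{-(\beta+4)/2}$, so $\Psi\to\infty$ when $\beta\le-2$.
\end{proof}

\begin{Remark}\label{rem2}
This is the only use of (A3). In cases (S) and (C), if $v$ takes a value $v'<\min v_\pm$, then
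\[
E_0\ge\int|\Psi(v)_x|\ge|\Psi(v_+)-\Psi(v_-)|+2\big(\Psi(\min v_\pm)-\Psi(v')\big).
\]
Hence \eqref{noA3} also keeps $v$ uniformly away from $b$.
\end{Remark}

We shall use the velocity potential
\begin{equation}\label{Pi}
\Pi(t,x)=\int_0^xu(t,x')\,dx'+\int_0^t\sigma(t',0)\,dt' .
\end{equation}
It satisfies $\Pi_x=u$, $\Pi_t=\sigma$ and $|\Pi(t,x)-\Pi(t,x')|\le C|x-x'|^{1/2}$.

\begin{Lemma}[Upper bound for $v$ when $\beta>-2$]\label{L3}
If $\beta>-2$, then $v\le C$.
\end{Lemma}

\begin{proof}
\emph{Step 1: the total pressure is positive on average.} By Lemma \ref{L2} and (A2), $K\le C$ and $|K'|\le CK$ on the range of $v$. Let $\omega(x)=L^{-1}\omega_1((x-x_1)/L)$, where $L\ge1$ and $\omega_1\ge0$ is a test function with integral $1$. Let $G$ be a primitive of $\nu$. Since $\Sigma=(Kv_x)_x-\frac12K'v_x^2$,
\[
\frac d{dt}\int\omega\big(\Pi-G(v)\big)=\int\omega(\bar p-p)+\int\omega_xKv_x+\frac12\int\omega K'v_x^2\le\frac{\bar p}4+\frac CL .
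\]
Here we used that $p\ge-a/b^2$ everywhere, and that $p\ge\frac34\bar p$ outside a set of measure at most $C$. Fix $L$ so that the right side is at most $\bar p/2$. We have $|\int\omega G(v)|\le C$ and $|\int\omega\Pi-\Pi(t,x_1)|\le C$. Therefore $\widetilde\Pi=\Pi-\bar pt$ satisfies
\begin{equation}\label{decay}
\widetilde\Pi(t_1,x_1)-\widetilde\Pi(t,x)\le C-\frac{\bar p}2(t_1-t)+C|x-x_1|^{1/2},\qquad t\le t_1 .
\end{equation}

\emph{Step 2: a subsolution near vacuum.} By (A2), $K/\nu^2=\rho^{3}\kappa/\mu^2$ decreases to $0$ on some half-line $[v_1,\infty)$, where we may assume that it is less than $1/4$. On this half-line define $\nu_1>\nu_2>0$ by
\[
\nu_1+\nu_2=\nu,\qquad \nu_1\nu_2=K .
\]
Then $\nu_2/\nu_1$ is decreasing, and $\nu_2\le2K/\nu\le Cv^{-\beta-4}\le Cv^{-2}$. Choose a smooth function $G_1$ on $[b,\infty)$ with $G_1'=\nu_1$ for $v\ge v_1$. Then $G_1=\mu_0\ln v+O(1)$, where $\mu_0=\mu(0)$.

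Put $F=G_1(v)-\widetilde\Pi$. Where $v>v_1$,
\[
F_t=-\nu_2u_x+\Sigma+p,\qquad F_{xx}=\nu_1v_{xx}+\nu_1'v_x^2-u_x ,
\]
and hence
\begin{equation}\label{sub}
F_t-\nu_2F_{xx}=p+\tfrac12\nu_1^2\Big(\frac{\nu_2}{\nu_1}\Big)'v_x^2\le\frac{C\theta}v .
\end{equation}

\emph{Step 3: the maximum principle.} Fix $(t_1,x_1)$, and for $t\le t_1$ let
\[
Z=\exp\Big\{\frac1{\mu_0}\Big(F+\widetilde\Pi(t_1,x_1)-\sqrt{1+(x-x_1)^2}\Big)\Big\}.
\]
By \eqref{decay},
\[
Z\le C_1v\,e^{-c(t_1-t)-c|x-x_1|},\qquad Z(t_1,x_1)\ge c\,v(t_1,x_1).
\]
Since $u_x,\sigma,v_{xx}\in L^2(0,T;H^1)$, the function $\bar Z(t)=\max_xZ$ is absolutely continuous. For almost every $t$ we have $F(t,\cdot)\in C^2$, and $\bar Z'=Z_t$ at a maximum point. If $\bar Z>C_1v_1$, then $v>v_1$ and $F_{xx}\le1$ at that point, and \eqref{sub} gives
\[
\mu_0\bar Z'\le Z\big(\nu_2+C\theta/v\big)\le Ce^{-c(t_1-t)}(1+\Theta).
\]
We integrate in $t$, take the supremum over $x_1$ and use \eqref{Theta}. This yields
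\[
\|v(t_1)\|_\infty\le C+C\int_0^{t_1}D\|v\|_\infty\,dt .
\]
Gronwall's inequality and \eqref{M} finish the proof.
\end{proof}

From now on $v$ lies in a compact subset of $(b,\infty)$.

\begin{Lemma}[Lower bound for $\theta$]\label{L4}
We have $\theta\ge C^{-1}$.
\end{Lemma}

\begin{proof}
Since $\nu u_x^2-\theta h'u_x\ge-C\theta^2$,
\[
c_v\Big(\frac1\theta\Big)_t\le\Big(\frac kv\Big(\frac1\theta\Big)_x\Big)_x+C .
\]
The weak maximum principle gives $\|1/\theta(t)\|_\infty\le\|1/\theta(t')\|_\infty+C(t-t')$ for $t'\le t$.

If $\inf_x\theta(t')<\bt/4$, then the integral of $|\theta_x|$ over $\{\bt/4<\theta<\bt/2\}$ is at least $\bt/4$. This set has measure at most $C$, so $D(t')\ge c_1>0$. By \eqref{M}, every time interval of length $1+M/c_1$ therefore contains a time $t'$ with $\theta(t')\ge\bt/4$. Start from such a time, or from $t'=0$ if $t\le1+M/c_1$.
\end{proof}

\begin{Lemma}[Derivatives and upper bound for $\theta$]\label{L5}
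We have $\theta\le C$ and $\|(v_{xx},u_x,\theta_x)\|\le C$.
\end{Lemma}

\begin{proof}
Below, $I$ is any subinterval of $[0,T]$ of length at most $1$. We shall repeatedly use the following remark. If $f\ge0$, $f(0)\le C$ and $\int_If\,dt\le C$ for all $I$, then for each $t$ there is $t'\in[t-1,t]\cap[0,T]$ with $f(t')\le C$. We say that we \emph{restart} at $t'$.

Let $g=\sqrt{K(v)}$ and $z=gv_x$. Then
\[
\|z\|\le C,\qquad \Sigma=gz_x,\qquad z_t=(gu_x)_x .
\]
By Lemma \ref{L4} and (A2), $k(\theta)\ge c$.

\emph{Step 1.} By \eqref{Theta}, $\int_I\Theta\,dt\le C$. Since $W'^2+|W|\le C\widetilde W$ on the range of $v$, we also have $\|p-\bar p\|^2+\|\zeta\|^2\le C\Theta$. Thus \eqref{mech} gives $\int_I\|u_x\|^2dt\le C$. Next,
\[
\int gz_x^2=\frac d{dt}\int uz+\int gu_x^2+\int\big(\nu u_x-(p-\bar p)\big)z_x .
\]
Hence $Y=\|u_x\|^2+\|z_x\|^2$ satisfies $\int_IY\,dt\le C$.

\emph{Step 2.} Multiply the momentum equation by $-u_{xx}$ and the equation for $z$ by $-z_{xx}$. The leading capillary terms cancel, and we obtain
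\[
\tfrac12Y'+\int\nu u_{xx}^2=\int(p_x-\nu_xu_x+2g_xz_x)u_{xx}+\int g_{xx}u_xz_x .
\]
We have $|\nu_x|+|g_x|\le C|z|$, $|g_{xx}|\le C(|z_x|+z^2)$ and $\|z\|_\infty^2\le C\|z_x\|$. So the last integral is at most $C\|u_x\|_\infty(1+Y)$. By \eqref{Theta}, $\|p_x\|^2\le C(\|\theta_x\|^2+\Theta^2)\le C(1+\|\theta_x\|^2)$. Using $\|u_x\|_\infty^2\le\|u_x\|\|u_{xx}\|$, we find
\begin{equation}\label{Y}
Y'+c\|u_{xx}\|^2\le C(1+Y)^2+C\|\theta_x\|^2 .
\end{equation}
Let $\bar Y=\sup_{[0,T]}Y$ and $\bar B=\sup_I\int_I\|\theta_x\|^2dt$, both of which are finite. Restarting and applying Gronwall's inequality, with $\int_I(1+Y)\,dt\le C$, we get $\bar Y\le C(1+\bar B)$.

\emph{Step 3.} Let $H=\int(\theta-2\bt)_+^2\le C\Theta$. Multiplying the temperature equation by $(\theta-2\bt)_+$ gives
\[
H'+c\int_{\{\theta>2\bt\}}\theta_x^2\le C\Theta\|u_x\|^2+C\Theta^2 .
\]
On the remaining set, $\int_{\{\theta\le2\bt\}}\theta_x^2\le CD$. Young's inequality and the second bound in \eqref{Theta} now give
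\[
H'+c\|\theta_x\|^2\le C(1+D+\|u_x\|^3).
\]
Restarting before $I$, we get $\bar B\le C(1+\bar Y^{1/2})$. Together with Step 2 this shows that $\bar Y+\bar B\le C$. Thus $\|(v_{xx},u_x)\|\le C$, and \eqref{Y} gives $\int_I\|u_x\|_\infty^2dt\le C$.

\emph{Step 4.} We have $c_v\theta_t-(k\theta_x/v)_x\le C(1+\|u_x\|_\infty^2)\theta$. The maximum principle and a restart give $\Theta\le C$. Finally, multiply the temperature equation by $k\theta_t$. For $H_1=\int k^2\theta_x^2/v$ this gives
\[
H_1'\le C\|u_x\|_\infty H_1+C(1+\|u_x\|_\infty^2).
\]
Since $\int_IH_1\,dt\le C$, one more restart gives $\|\theta_x\|\le C$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{P2} and Theorem \ref{T1}.} By Lemmas \ref{L2}--\ref{L4} and \ref{L5}, $v$ and $\theta$ stay in compact sets, so $\|(u_x,\theta_x)\|^2\le CD$. The proposition follows.

By Lemma \ref{L1}, \eqref{M} holds on any bounded interval of existence. Propositions \ref{P1} and \ref{P2} then give the global solution. If $m$ is bounded, so is $\int W_1(v)$. Then $\widetilde E\le E_0+C$ and $\int_0^tD\,dt'=E_0-E(t)\le E_0+C$, so $M$ can be chosen independently of $T$. \qed

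\section{Proof of Theorem \ref{T2}}

Assume that $m$ is bounded. Then \eqref{bounds} holds, $\widetilde E\le C$, and by \eqref{sigma}
\begin{equation}\label{sigL2}
\|\sigma(t)\|\le C .
\end{equation}

\begin{Lemma}\label{L6}
$\|(u,\zeta)(t)\|_\infty\to0$ as $t\to\infty$.
\end{Lemma}

\begin{proof}
The pair $(u,\zeta)$ is bounded in $H^1$, and by \eqref{sys} its time derivative is bounded in $H^{-1}$. By interpolation it is uniformly continuous in $t$ with values in $L^\infty$. Moreover $\|(u,\zeta)\|_\infty^4\le C\|(u_x,\theta_x)\|^2$, which is integrable on $(0,\infty)$.
\end{proof}

\begin{Lemma}[Local limits]\label{L7}
Let $t_n\to\infty$ and $x_n\in\R$. A subsequence of $v(t_n,x_n+\cdot)$ converges in $C^1_{\rm loc}$ to a function $Q$, which is either constant and equal to a well, or a profile. In both cases
\begin{equation}\label{first}
\tfrac12K(Q)Q'^2=W(Q).
\end{equation}
\end{Lemma}

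\begin{proof}
A convergent subsequence exists by \eqref{bounds}. Since
\[
\sup_{0\le t\le1}\|v(t_n+t)-v(t_n)\|\le\int_{t_n}^{t_n+1}\|u_x\|\,dt\to0,
\]
the functions $v(t_n+t,x_n+\cdot)$ converge to the same limit $Q$ in $C^1_{\rm loc}$, uniformly for $t\in[0,1]$. By Lemma \ref{L6} and \eqref{sigma}, the corresponding translates of $\sigma$ converge in distributions to
\[
W'(Q)-(K(Q)Q')'+\tfrac12K'(Q)Q'^2 .
\]
This limit is constant, because $\sigma_x=u_t$ and $u\to0$. It belongs to $L^2$ by \eqref{sigL2}. So it vanishes, and $Q$ solves \eqref{prof}.

By Fatou's lemma, $Q'^2+\widetilde W(Q)$ is integrable. Hence $Q$ tends to wells at $\pm\infty$, and the first integral $\frac12KQ'^2-W(Q)$ of \eqref{prof} is zero.

If $Q$ is not constant, then by uniqueness for \eqref{prof} it never takes the value of a well. It leaves a well at $-\infty$, and by \eqref{first} it is strictly monotone as long as $W(Q)>0$. Its range has compact closure in $(b,\infty)$, so it must approach the next zero of $W$. In case (S) there is no such zero. In case (C) this zero is the other well, and $Q$ is an interface. In case (M) it is the simple zero $v_*$, which is reached at a finite point. Then $Q$ is symmetric about that point and is the critical nucleus.
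\end{proof}

\noindent{\bf Proof of Theorem \ref{T2}.} In case (S) all local limits equal $v_-$, so \eqref{res} holds with $N=0$. Consider cases (C) and (M).

\emph{Step 1: the curves $X_j$.} Since $W(v_\#)>0$, Lemma \ref{L7} gives $T_0$ such that, for $t\ge T_0$, we have $|v_x|\ge c$ wherever $v=v_\#$. On bounded time intervals the points where $v=v_\#$ stay in a bounded set, because $v-v_0\in C([0,T];H^2)$. By the implicit function theorem they form finitely many disjoint continuous curves on $[T_0,\infty)$, and $v_x$ has constant sign along each curve.

In case (C) we keep all these curves. In case (M) we keep those at which $v$, as a function of $x$, enters the new phase. Call them $X_1<\dots<X_N$.

A profile is determined by $Q(0)=v_\#$ and the sign of $Q'(0)$. Hence Lemma \ref{L7} gives normalized profiles $Q_j$ with
\begin{equation}\label{loc}
v(t,X_j(t)+\cdot)\to Q_j\quad\text{in }C^1_{\rm loc}\quad\text{as }t\to\infty .
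\end{equation}
Each $Q_j$ has exactly one crossing of $v_\#$ of the kind we kept, and this crossing is transversal. Therefore $X_{j+1}-X_j\to\infty$. In case (C) the signs of $v_x$ alternate. So the interfaces alternate, and $N$ is odd exactly when $v_-\ne v_+$.

\emph{Step 2: uniform convergence.} Let $t_n\to\infty$ and $x_n\in\R$. Pass to a subsequence along which either $x_n-X_j(t_n)$ converges for some $j$, or $|x_n-X_j(t_n)|\to\infty$ for all $j$.

In the first case, the expression in \eqref{res} tends to $0$ at $(t_n,x_n)$ by \eqref{loc} and Lemma \ref{L6}. In the second case, a local limit at $(t_n,x_n)$ cannot be a profile, since its transversal crossing would produce one of the points $X_j(t_n)$ at bounded distance from $x_n$. So the limit is a well. In case (M) it is $v_-$. In case (C) it is the well on the same side of $v_\#$ as $v(t_n,x_n)$, and this side is determined by the number of points $X_j(t_n)$ to the left of $x_n$. Thus the expression in \eqref{res} tends to $0$ again. This proves \eqref{res}.

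\emph{Step 3: energy and displacement.} Fix a large $L$. For large $t$, \eqref{res} shows that $W(v)\ge0$ outside the disjoint intervals $[X_j-L,X_j+L]$. We apply \eqref{loc} on these intervals and then let $L\to\infty$. This gives $NE_*\le\lim E(t)\le E_0$, and (i) follows.

Increase $T_0$ if necessary. By \eqref{loc}, if $t,t'\ge T_0$ and $|X_j(t)-X_j(t')|=1$, then $\|v(t)-v(t')\|\ge c$. Since $v_t=u_x$, counting successive unit displacements gives
\begin{equation}\label{disp}
|X_j(t)-X_j(t')|\le1+C\int_{t'}^t\|u_x\|\,dt'',\qquad T_0\le t'\le t .
\end{equation}
As $\|u_x\|\in L^2(0,\infty)$, we get $X_j=o(\sqrt t)$. We set $X_j(t)=X_j(T_0)$ for $t<T_0$.

\emph{Step 4: proof of (ii).} We no longer assume that $m$ is bounded. At any time at which $v$ does not go beyond $v_*$, we have $W(v)\ge0$ on $\R$. At such a time
\begin{equation}\label{well}
2\Big|\int_{v_-}^{v(t,x)}\sqrt{2KW}\,dr\Big|\le E(t)\le E_0<E_*\qquad\text{for all }x .
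\end{equation}
So $v(t,\cdot)$ cannot touch $v_*$ without going beyond it. By continuity in $t$, either $v$ stays short of $v_*$ for all $t$, or it goes beyond $v_*$ for all $t$.

In the first case, \eqref{well} keeps $v$ at a fixed distance from $v_*$. Then $W(v)\ge c$ wherever $v$ is beyond $v_\#$, so $m\le CE_0$. Thus \eqref{res} holds, and $N=0$ because $E_0<E_*$. In the second case, if $m$ were bounded we would again have $N=0$, and $v$ would converge uniformly to $v_-$. This is impossible. \qed

\section{Proof of Theorem \ref{T3}}

We use the entropy balance
\begin{equation}\label{ent}
s_t=J_x+\varsigma,\qquad J=\frac{k\theta_x}{v\theta},\qquad \varsigma\ge0,\qquad \int\varsigma=\frac D\bt .
\end{equation}
Recall that $\|(u_x,\theta_x,J)\|^2\le CD$ and $\int_0^\infty D\,dt\le E_0$.

Fix $T\ge2$. All constants below are independent of $T$. For $0\le t\le T$ put
\[
\tau=T+1-t,\qquad x_T=X(T),\qquad \delta(t)=1+|X(t)-x_T|,\qquad \mathcal R=\ln T+\Big(\ln T\,\sup_{[0,T]}\delta\Big)^{1/2}.
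\]
Let $v^T$ be the step function equal to $v_\pm$ for $\pm(x-x_T)>0$. Put $h^T=h(v^T)$, $s^T=s(v^T,\bt)$ and $\phi=v-v^T$. We write $[v]=v_+-v_-$ and $[s]=s_+-s_-=h(v_+)-h(v_-)\ne0$.

For $t\ge T_0$ and $\pm(x-X(t))>0$, the value $v$ lies on the same side of $v_\#$ as $v_\pm$, so $|v-v_\pm|^2\le CW(v)$. Let $I_t$ be the interval between $X(t)$ and $x_T$. It follows that, for all $t\in[0,T]$,
\begin{equation}\label{phi}
\|\phi\|_{L^2(\R\setminus I_t)}\le C,\qquad \|\phi\|^2\le C\delta .
\end{equation}
By \eqref{disp}, $\delta\le C_2\sqrt\tau$. Fix a test function $\chi_1$ equal to $1$ on $[-C_2,C_2]$, and let $\chi(t,x)=\chi_1((x-x_T)/\sqrt\tau)$. Then $\chi=1$ on $I_t$.

\begin{Lemma}\label{L8}
We have $\delta\le C\tau^{1/4}$, and the potential \eqref{Pi} satisfies
\begin{equation}\label{Piest}
|\Pi(t,x)-\Pi(T,x_T)|\le C\big(\tau^{1/2}+|x-x_T|^{1/2}\big).
\end{equation}
\end{Lemma}

\begin{proof}
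Fix $t$, and test \eqref{ent} on $[t,T]$ with the time-independent function $\chi(t,\cdot)$. This gives
\[
\Big|\int\chi\,(s(T)-s(t))\Big|\le C\tau^{-1/4}\int_t^T\sqrt D\,dt'+C\le C\tau^{1/4}.
\]
At each time, $s$ differs from the step function with jump at $X$ by a function that is bounded in $L^2$. So the left side equals $|[s]|\,|X(t)-x_T|+O(\tau^{1/4})$. This proves the first claim.

By \eqref{sigL2}, the mean value of $\Pi$ over $[x_T,x_T+\tau]$ changes by at most $C\tau\cdot\tau^{-1/2}$ between the times $t$ and $T$. Together with $|\Pi(t,x)-\Pi(t,x')|\le C|x-x'|^{1/2}$, this gives \eqref{Piest}.
\end{proof}

The next lemma says that, on average, the interface is at the saturation temperature.

\begin{Lemma}\label{L9}
$\displaystyle\Big|\int_0^T\tau^{-1/2}\zeta(t,x_T)\,dt\Big|\le C\mathcal R$.
\end{Lemma}

\begin{proof}
Let $\xi=W(v)-\frac12Kv_x^2$, so that $\int|\xi|\le E_0$. Multiplying \eqref{sigma} by $v_x$ gives
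\[
\sigma v_x+\zeta h(v)_x=\xi_x+\nu u_xv_x .
\]
Multiply by $\chi$ and integrate, writing $v=v^T+\phi$ and $h=h^T+(h-h^T)$. We obtain
\[
[v]\sigma(t,x_T)+[s]\zeta(t,x_T)=\int(\chi\sigma)_x\phi+\int(\chi\zeta)_x(h-h^T)-\int\chi_x\xi+\int\chi\nu u_xv_x .
\]
Since $\sigma_x=u_t$ and $\phi_t=u_x$,
\[
\int\chi\sigma_x\phi=\frac d{dt}\int\chi u\phi-\int\chi_tu\phi-\int\chi uu_x .
\]
The functions $\chi_x=O(\tau^{-1/2})$ and $\chi_t=O(\tau^{-1})$ vanish on $I_t$. Hence \eqref{sigL2} and \eqref{phi} give the dynamic Clausius--Clapeyron relation
\begin{equation}\label{CC}
[v]\sigma(t,x_T)+[s]\zeta(t,x_T)=\frac d{dt}\int\chi u\phi+O\big(\tau^{-1/2}+\sqrt{D\delta}\big).
\end{equation}

Multiply \eqref{CC} by $\tau^{-1/2}$ and integrate over $[0,T]$. By the Cauchy--Schwarz inequality, the error term contributes $O(\mathcal R)$. Since $|\int\chi u\phi|\le C\delta^{1/2}\le C\tau^{1/8}$, the time derivative contributes $O(1)$ after an integration by parts. Finally, $\sigma(t,x_T)=\partial_t(\Pi(t,x_T)-\Pi(T,x_T))$. Another integration by parts and \eqref{Piest} give $\int_0^T\tau^{-1/2}\sigma(t,x_T)\,dt=O(\ln T)$.
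\end{proof}

\noindent{\bf Proof of Theorem \ref{T3}.} Define the step functions
\[
A=\frac{c_v}\bt+\frac{h'(v^T)^2}{W''(v^T)},\qquad B=\frac{h'(v^T)}{W''(v^T)},\qquad \Lambda=\frac{k(\bt)}{v^T\bt},
\]
so that $\Lambda/A=d_\pm$ for $\pm(x-x_T)>0$. Expand $s$ and \eqref{sigma} about $(v^T,\bt)$ and eliminate $\phi$ from the linear terms. This gives
\begin{equation}\label{lin}
\begin{aligned}
s-s^T&=A\zeta+B\sigma-B(\nu u_x-\Sigma)+O(\phi^2+\zeta^2),\\
J&=\Lambda\zeta_x+O\big((|\phi|+|\zeta|)|\zeta_x|\big).
\end{aligned}
\end{equation}

Let $\varphi_\tau(x)=\erfc(|x|/\sqrt{4d_\pm\tau})$ for $\pm x\ge0$, and $\varphi(t,x)=\varphi_\tau(x-x_T)$. Then $\varphi(t,x_T)=1$, and $A\varphi_t+\Lambda\varphi_{xx}=0$ for $x\ne x_T$. At $x_T$ the function $\Lambda\varphi_x$ jumps by $-c_*\tau^{-1/2}$, where $c_*>0$ is a constant. Consequently
\begin{equation}\label{adj}
\int\big(A\varphi_t\zeta-\Lambda\varphi_x\zeta_x\big)=-c_*\tau^{-1/2}\zeta(t,x_T).
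\end{equation}

We now estimate the error terms in \eqref{lin}. Since $|\varphi_t|\le C\min\{\tau^{-1},|x-x_T|\tau^{-3/2}\}$, \eqref{phi} and Lemma \ref{L8} give
\[
\int|\varphi_t|(\phi^2+\zeta^2)\le C\tau^{-1}+C\delta^2\tau^{-3/2}\le C\tau^{-1}.
\]
The function $B\varphi_t$ vanishes at $x_T$, so it belongs to $H^1$. Using $\Sigma=(Kv_x)_x-\frac12K'v_x^2$,
\[
\Big|\int B\varphi_t\Sigma\Big|\le C\|(B\varphi_t)_x\|+C\|\varphi_t\|_\infty\le C\tau^{-1}.
\]
Also
\[
\int|\varphi_t||u_x|+\int|\varphi_x|(|\phi|+|\zeta|)|\zeta_x|\le C\tau^{-1/2}\sqrt{D\delta}.
\]
Testing \eqref{ent} with $\varphi$ and using \eqref{lin} and \eqref{adj}, we arrive at
\begin{equation}\label{dual}
\frac d{dt}\int\varphi(s-s^T)=-c_*\tau^{-1/2}\zeta(t,x_T)+\int B\varphi_t\sigma+O\big(\tau^{-1}+\tau^{-1/2}\sqrt{D\delta}+D\big).
\end{equation}

Integrate \eqref{dual} over $[0,T]$. The first term on the right is $O(\mathcal R)$ by Lemma \ref{L9}, and the last is $O(\mathcal R)$ as before. In the second term, write $\sigma=\partial_t(\Pi-\Pi(T,x_T))$ and integrate by parts in time. We have
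\[
\int\big(|\varphi_t|+\tau|\varphi_{tt}|\big)\big(\tau^{1/2}+|x-x_T|^{1/2}\big)\le C,
\]
so \eqref{Piest} shows that this term contributes $O(\ln T)$. At $t=T$ we have $\tau=1$ and $\|s-s^T\|\le C$, so $\int\varphi(s-s^T)=O(1)$. Therefore
\begin{equation}\label{zero}
\int\varphi_{T+1}(x-x_T)\,(s_0-s^T)\,dx=O(\mathcal R).
\end{equation}

Let $s^0$ be the step function equal to $s_\pm$ on $\R_\pm$. By Lemma \ref{L8}, $|x_T|\le CT^{1/4}$. Hence $\|\varphi_{T+1}(\cdot-x_T)-\varphi_T\|\le C$. Since $s_0-s^0\in L^2$, it follows that
\[
\int\varphi_{T+1}(x-x_T)(s_0-s^0)=-[s]\mathcal X(T)+O(1).
\]
Moreover,
\[
\int\varphi_{T+1}(x-x_T)(s^0-s^T)=[s]x_T+O(x_T^2T^{-1/2})=[s]X(T)+O(1).
\]
With $X^*(T)=\sup_{[0,T]}|X|$, \eqref{zero} thus becomes
\[
|X(T)-\mathcal X(T)|\le C\ln T+C\sqrt{X^*(T)\ln T}.
\]
Taking the supremum over times in $[2,T]$ and using Young's inequality, we get $X^*(T)\le2\mathcal X^*(T)+C\ln T$. This proves \eqref{law}.

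Finally, $|\mathcal X(t)|\le Ct^{1/4}\|s_0-s^0\|$, and $\mathcal X$ is bounded if $s_0-s^0\in L^1$. Since $L^1\cap L^2$ is dense in $L^2$, we have $\mathcal X^*(t)=o(t^{1/4})$. The last assertions of the theorem now follow from \eqref{law}. \qed

\end{document}
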